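\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage[left=3cm,right=3cm,top=3cm,bottom=3cm]{geometry}
\usepackage{enumitem}
\usepackage{amsmath,amsfonts,amssymb,amsthm,mathrsfs}

\DeclareMathOperator{\dist}{dist}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\sL}{\mathscr{L}}
\newcommand{\tL}{\widetilde{\mathcal{L}}}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{rem}[theo]{Remark}
\newtheorem{quest}{Question}
\numberwithin{equation}{section}

\title{A Multidimensional Birkhoff Theorem without Exactness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Let $M$ be a closed manifold and let $\cL\subset T^*M$ be a closed connected Lagrangian submanifold invariant under a Tonelli flow. We prove that $\cL$ projects to $M$ without singularities if and only if its Maslov class vanishes. No assumption is made on the Liouville class of $\cL$, on its isotopy class, or on the dynamics that it carries. The same characterization holds for time-periodic Hamiltonians, with the Maslov class of the suspension of $\cL$. We also obtain a version in which invariance is replaced by the convergence of two subsequences of iterates. The proof is a mountain pass argument, and uses neither a global generating function nor Floer homology.
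\end{abstract}

\tableofcontents

\addcontentsline{toc}{section}{Introduction}
\section*{Introduction}

\subsection{Overview}

An essential closed curve that is invariant under an area preserving twist map of the annulus must be a Lipschitz graph. This is Birkhoff's theorem \cite{Bir22}. Its hypothesis on the curve is purely topological. The search for an analogue in higher dimension has followed two lines.\\

The first line is that of Herman \cite{Her89}, Polterovich \cite{Pol91}, and Bialy and Polterovich \cite{BP89,BP92a,BP92b}. When the Hamiltonian is convex in the momenta, the orbits on an invariant Lagrangian submanifold cross the singular locus of its projection in one direction only. If the Maslov class vanishes, a singular point therefore cannot be chain recurrent. This gives graph theorems under a recurrence assumption on the restricted dynamics. It does not exclude orbits that cross the singular locus on their way from a repeller to an attractor. Bialy and Polterovich asked whether the recurrence assumption can be removed (see the introduction of \cite{Arn10}).\\

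The second line starts with Arnaud \cite{Arn10}, who removed it for submanifolds Hamiltonianly isotopic to the zero section. Her theorem was extended to Lipschitz submanifolds by Bernard and dos Santos \cite{BdS12}, to exact ones by Amorim, Oh and dos Santos \cite{AOS18}, and to time-periodic Hamiltonians by Arnaud and Venturelli \cite{AV17}. Charfi \cite{Cha25} replaced invariance by the convergence of two subsequences of iterates, and Charfi and Trifa \cite{CT26} treated a class of $C^0$ limits of exact Lagrangians. These proofs compare a Liouville primitive with a graph selector. They all require exactness, up to translation by a closed one-form of the base.\\

In this paper we remove recurrence and exactness at the same time. We show that the Maslov class is the only obstruction: \emph{an invariant Lagrangian submanifold of a Tonelli flow has a caustic if and only if its Maslov class is non-zero.}\\

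The main difficulty is that a vanishing Maslov class does not provide a graph selector. Ekholm, Eliashberg, Murphy and Smith \cite[Corollary 1.6]{EEMS13} found a Lagrangian embedding of $S^1\times S^2$ in $\R^6$ with zero Maslov class. A small copy of it fits in any cotangent bundle of dimension six, where it is displaceable and does not even project onto the base. So we cannot assume that the Hamilton--Jacobi equation has a subsolution related to $\cL$, or that the action is bounded from below.\\

Instead, we study the action of curves whose remote past is an orbit in the sheet of $\cL$ of lowest Maslov index. If there is a caustic, we show that this action can be made arbitrarily negative. An orbit that stays in the lowest sheet forever is a strict local minimizer, so it is separated from the low values by a mountain pass of finite height. We then prove that this height drops by a fixed amount each time the orbit is prolonged by a fixed time, which is absurd. The ingredients are classical: fields of extremals, Jacobi's condition, and the shortening and minimax methods of Birkhoff \cite{Bir17}. The monotonicity of the index comes from the first line of work above, and the use of calibration defects comes from Fathi's weak KAM theory \cite{Fat08}, as in \cite{AV17,Cha25}.

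\subsection{Notations and Main Results}

Let $M$ be a closed connected Riemannian manifold of dimension $d$. We write $\pi:T^*M\to M$ for the projection, $\lambda=p\,dq$ for the Liouville form, and $\T^1=\R/\mathbb{Z}$.

\begin{defi}
A $C^2$ Hamiltonian $H:\T^1\times T^*M\to\R$ is \emph{Tonelli} if $\partial_{pp}H$ is positive definite, $H$ is superlinear in the fibres, and its flow $\phi_H^{s,t}$ is complete. We set $\phi_H^t=\phi_H^{0,t}$.
\end{defi}

Throughout, a \emph{Lagrangian submanifold} $\cL\subset T^*M$ is embedded, of class $C^1$, connected, compact and without boundary. A point of $\cL$ is \emph{singular} if it is a critical point of $\pi_{|\cL}$, and \emph{regular} otherwise. The \emph{caustic} is the projection of the singular set. We call $\cL$ a \emph{multigraph} if it has no singular point. In that case $\cL\to M$ is a finite covering, whose local branches are graphs of closed one-forms.

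The metric makes each tangent space of $T^*M$ a Hermitian space, of which the vertical subspace is a real form. Every Lagrangian plane is the image of the vertical under a unitary map $g$, and its \emph{phase} $\det(g)^2\in S^1$ does not depend on the choice of $g$. The \emph{Maslov class} of $\cL$ is the class in $H^1(\cL;\mathbb{Z})$ of the map sending $z$ to the phase of $T_z\cL$.

We set $\cL_t=\phi_H^t(\cL)$. When $\cL_1=\cL$, the \emph{suspension} of $\cL$ is the closed manifold
\begin{equation}
\sL=\{(t,z)\in\T^1\times T^*M \;|\; z\in\cL_t\}.
\end{equation}
Its Maslov class is defined by the phase of $T_z\cL_t$. This is the usual Maslov class of the Lagrangian submanifold of $T^*(\T^1\times M)$ obtained by giving the value $-H$ to the variable conjugate to time.

\begin{theo}\label{Main}
Let $H:\T^1\times T^*M\to\R$ be a Tonelli Hamiltonian and let $\cL$ be a Lagrangian submanifold such that $\phi_H^1(\cL)=\cL$. Then all the $\cL_t$ are multigraphs if and only if the Maslov class of $\sL$ vanishes.
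\end{theo}

If $H$ is autonomous and $\cL$ is invariant under its flow, then $\sL=\T^1\times\cL$. We obtain the statement announced above.

\begin{cor}\label{CorAut}
A Lagrangian submanifold invariant under an autonomous Tonelli flow is a multigraph if and only if its Maslov class vanishes.
\end{cor}

This applies to every Lagrangian submanifold of an energy level, for instance of the unit cotangent bundle of a Riemannian metric. In many situations the covering has a single sheet.

\begin{cor}\label{CorGraph}
In the setting of Theorem \ref{Main}, assume that the Maslov class of $\sL$ vanishes. Then every $\cL_t$ is the graph of a closed one-form in each of the following cases:
\begin{enumerate}[label=\roman*.]
\item $M$ is a torus;
\item no finite cover of $M$ fibres over the circle, as when $\pi_1(M)$ is finite or $\chi(M)\neq0$;
\item $\pi_1(\cL)\to\pi_1(M)$ is onto;
\item $\cL$ is exact.
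\end{enumerate}
\end{cor}

The next consequence shows that the examples of \cite{EEMS13} cannot lie in a fibrewise convex energy level.

\begin{cor}\label{CorEucl}
Let $H:\R^{2d}\to\R$ be a $C^2$ function with $\partial_{pp}H>0$. Every Lagrangian submanifold contained in a level of $H$ has non-zero Maslov class.
\end{cor}

As in \cite{Cha25}, invariance can be relaxed. We say that a sequence of smooth Lagrangian submanifolds \emph{converges tamely} to a smooth Lagrangian submanifold $\cL_\infty$ if, in a Weinstein neighbourhood of $\cL_\infty$, its terms are eventually graphs of differentials $df_k$ with $f_k\to0$ in the $C^2$ topology. A time $t$ is \emph{singular} for the orbit of $z\in\cL$ if $\phi_H^t(z)$ is a singular point of $\cL_t$.

\begin{theo}\label{Rec}
Let $H$ be a smooth Tonelli Hamiltonian and let $\cL$ be a smooth Lagrangian submanifold with vanishing Maslov class. Assume that the orbit of some point of $\cL$ has finitely many singular times. Assume also that there are integers $n_k,m_k\to+\infty$ such that $\cL_{n_k}$ and $\cL_{-m_k}$ converge tamely to Lagrangian submanifolds $\cL_\omega$ and $\cL_\alpha$. Then all the $\cL_t$ are multigraphs.
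\end{theo}

\begin{rem}
Three examples explain the form of the statements.
\begin{enumerate}
\item (Several sheets) On the flat Klein bottle, the quotient of $\R^2$ by $q\mapsto(q_1+1,q_2)$ and $q\mapsto(-q_1,q_2+1)$, the set $\{p=(\pm1,0)\}$ is a connected two-sheeted multigraph invariant under the geodesic flow.
\item (Homology is not enough) On the round $S^3$, the unit covectors tangent to the great circles through a pole form an invariant Lagrangian $S^2\times S^1$. Its projection has degree two and is singular over both poles.
\item (The suspension is needed) If $H$ is a harmonic oscillator of period one near a point, then $\phi_H^1$ is the identity near that point. It preserves a small copy of the example of \cite{EEMS13}, which has zero Maslov class and is not a multigraph.
\end{enumerate}
\end{rem}

\begin{rem}
\begin{enumerate}
\item (Exact submanifolds) If $\cL$ is smooth and exact, its suspension is an exact Lagrangian submanifold of $T^*(\T^1\times M)$ once a suitable constant is added to $H$. Closed exact Lagrangians of cotangent bundles have zero Maslov class \cite{Kra13}. For smooth data, Corollary \ref{CorGraph} therefore contains the theorems of \cite{Arn10,AV17}.
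\item (Weaker topologies) Theorem \ref{Rec} does not require exactness, but it uses a stronger convergence than \cite{Cha25,CT26}. It does not contain those results, and we do not address the questions raised there on Hausdorff or spectral recurrence.
\item (Frequency of crossings) Theorem \ref{Main} shows that a caustic forces a loop of non-zero Maslov index. One may hope for a dynamical version of this.
\begin{quest}
If $\sL$ has a singular point, does it carry an invariant measure whose typical orbits cross the singular set with positive frequency?
\end{quest}
\end{enumerate}
\end{rem}

\subsection{Structure of the Article}

Section \ref{SecExt} reduces Theorem \ref{Main} to the non-existence of a certain function on $\sL$, which we call a countdown. Section \ref{SecTrial} introduces the space of trial curves and two deformations that decrease their action. Section \ref{SecLower} shows that a trial curve can be lowered by a large amount if it follows, for a long time, an orbit outside the lowest sheet. Section \ref{SecProof} contains the mountain pass argument and the proofs of the main results.

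\section{Extension of the Lagrangian Submanifold}\label{SecExt}

\subsection{Liouville Primitives}

Let $L(t,q,v)=\max_p\{p(v)-H(t,q,p)\}$ be the Lagrangian of $H$. An \emph{extremal} is the projection to $M$ of an orbit of $H$. Since the velocity determines the momentum, two orbits whose projections agree on a time interval are equal.

Let $\tL$ be the universal cover of $\cL$, and let $h_0$ be a primitive of $\lambda$ on $\tL$. For $x\in\tL$, we denote by $x(t)=(q_x(t),p_x(t))\in\cL_t$ the orbit of the point of $\cL$ below $x$. We define
\begin{equation}
h(t,x)=h_0(x)+\int_0^tL(s,q_x,\dot q_x)\,ds,\qquad \Pi(t,x)=(t,q_x(t)).
\end{equation}
The first variation formula gives $dh=p\,dq-H\,dt$ on $\R\times\tL$. We call $(t,x)$ regular if $x(t)$ is a regular point of $\cL_t$. Near such a point, $\Pi$ is a $C^1$ diffeomorphism and $h=u\circ\Pi$. Here $u$ is a $C^2$ solution of the Hamilton--Jacobi equation
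\begin{equation}\label{HJ}
\partial_tu+H(t,q,d_qu)=0,
\end{equation}
and the graph of $d_qu(t,\cdot)$ is a piece of $\cL_t$.

When $\cL_1=\cL$, the map $(t,x)\mapsto(t \bmod 1,x(t))$ is a covering $\R\times\tL\to\sL$. We use it to view functions on $\sL$ as functions of $(t,x)$. All the uniform constants below come from the compactness of $\sL$.

\subsection{Maslov Index and Countdowns}

Suppose that the Maslov class of $\cL$ vanishes. The phase of $T_{\phi_H^t(z)}\cL_t$ can then be written $e^{2\pi i\vartheta(t,z)}$, with $\vartheta:\R\times\cL\to\R$ continuous. We recall a standard fact \cite{Dui76,BP92a}.

\begin{prop}\label{Index}
The singular times of each orbit are isolated. With a suitable sign convention for the phase, there is a locally constant integer-valued function $\mu$ on the regular points of $\R\times\cL$ such that $|\mu-\vartheta|\le d$ and
\begin{equation}\label{Mono}
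\mu(t,z)-\mu(s,z)=\sum_{s<r<t}\dim\big(T_{\phi_H^r(z)}\cL_r\cap\ker d\pi\big)
\end{equation}
whenever $s<t$ are regular times for $z$. If $\cL_1=\cL$ and the Maslov class of $\sL$ vanishes, then $\vartheta$ and $\mu$ descend to $\sL$.
\end{prop}

Explicitly, $\mu=\vartheta-\frac1{2\pi}\sum_j\theta_j$, where the $e^{i\theta_j}$, with $0<\theta_j<2\pi$, are the eigenvalues of $gg^{T}$ and $g$ is as in the definition of the phase. The number $1$ is an eigenvalue exactly at singular points. Along an orbit, the crossing form with the vertical is the restriction of $\partial_{pp}H$. Hence the eigenvalues pass through $1$ at isolated times, and always in the same direction.

From now until the end of Subsection \ref{SecDecay}, we assume that $\cL_1=\cL$.

\begin{defi}
A \emph{countdown} is a continuous function $m:\sL\to[-\infty,+\infty]$ such that
\begin{enumerate}[label=\roman*.]
\item $m(t+s,x)=m(t,x)-s$ for all $t,s\in\R$ and $x\in\tL$;
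\item the points where $m>0$ are regular;
\item the set $\{m=0\}$ is non-empty and consists of singular points.
\end{enumerate}
\end{defi}

A countdown takes both values $\pm\infty$, as one sees at the $\alpha$- and $\omega$-limit points of an orbit through $\{m=0\}$.

\begin{prop}\label{Count}
If the Maslov class of $\sL$ vanishes and $\sL$ has a singular point, then $\sL$ has a countdown.
\end{prop}

\begin{proof}
The function $\mu$ is bounded. Let $\mu_0$ be its minimum, and let $U\subset\R\times\cL$ be the open set of regular points where $\mu=\mu_0$. By \eqref{Mono}, if $(t,z)\in U$ then $(s,z)\in U$ for all $s<t$. Hence $U=\{t<\tau(z)\}$ for a lower semicontinuous function $\tau:\cL\to[-\infty,+\infty]$.

If $\tau(z)<t$, pick a regular time $t'\in(\tau(z),t)$. Then $\mu(t',\cdot)>\mu_0$ near $z$, so that $\tau\le t'$ near $z$. Thus $\tau$ is continuous. If $\tau(z)$ is finite, the point $(\tau(z),z)$ lies in $\overline U\setminus U$. It is singular because $\mu$ is locally constant at regular points.

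The set $U$ is neither empty nor the whole of $\R\times\cL$. As $\cL$ is connected, $\tau$ takes a finite value. Finally, since $\mu$ descends to $\sL$, we have $\tau\circ\phi_H^1=\tau-1$. Therefore $m(t,z)=\tau(z)-t$ descends to a countdown on $\sL$.
\end{proof}

The heart of the paper is the following statement, in which the Maslov class no longer appears.

\begin{theo}\label{Core}
The suspension $\sL$ has no countdown.
\end{theo}

We argue by contradiction. \emph{Until the end of Subsection \ref{SecDecay}, we fix a countdown $m$.}

\section{Trial Curves}\label{SecTrial}

\subsection{Action and Defect of Calibration}

\begin{defi}
A \emph{trial curve} with final time $b$ is a pair $\xi=(x,\gamma)$, where $x\in\tL$ and $\gamma:(-\infty,b]\to M$ is locally Lipschitz, such that for some $a\le b$,
\begin{equation*}
m(a,x)>0\qquad\text{and}\qquad\gamma=q_x\ \text{ on }(-\infty,a].
\end{equation*}
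Such an $a$ is called a \emph{starting time}. The \emph{action} of $\xi$ is
\begin{equation}
S(\xi)=h(a,x)+\int_a^bL(t,\gamma,\dot\gamma)\,dt.
\end{equation}
\end{defi}

Any time earlier than a starting time is again a starting time, and $S(\xi)$ does not depend on this choice. If $m(\cdot,x)>-\infty$, the orbit of $x$ gives a trial curve $\xi_{b,x}=(x,q_{x|(-\infty,b]})$, of action $h(b,x)$.

\begin{defi}
A \emph{path} of trial curves is a family $\xi_s=(x_s,\gamma_s)$, with $s$ in a compact interval, such that
\begin{enumerate}[label=\roman*.]
\item the $\xi_s$ have the same final time $b$, the same final point $\gamma_s(b)$, and a common starting time $a$;
\item $x_s$ is continuous in $s$;
\item the curves $\gamma_{s|[a,b]}$ are uniformly Lipschitz and depend continuously on $s$ in $W^{1,1}$.
\end{enumerate}
A \emph{descent} is a path along which $S$ never exceeds its initial value. We say that $\xi$ \emph{can be lowered by $\delta$ before time $t$} if there is a descent from $\xi$ that leaves the curve unchanged on $[t,b]$ and ends with action at most $S(\xi)-\delta$.
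\end{defi}

The action is continuous along a path. Paths can be concatenated. Gluing two continuous families of curves at a time that depends continuously on $s$ preserves condition iii.

\begin{lem}\label{Defect}
Let $u$ be a $C^1$ solution of \eqref{HJ} on an open subset of $\R\times M$, and set $V=\partial_pH(t,q,d_qu)$. Let $\gamma:[t',t'']\to M$ be a Lipschitz curve whose graph lies in this open set. Then the defect of calibration
\begin{equation*}
e=\int_{t'}^{t''}L(t,\gamma,\dot\gamma)\,dt-\big[u(t'',\gamma(t''))-u(t',\gamma(t'))\big]
\end{equation*}
is non-negative. If $t''-t'\le1$, then
\begin{equation}\label{DefectEst}
\int_{t'}^{t''}\Vert\dot\gamma-V(t,\gamma)\Vert\,dt\le C(\sqrt e+e),
\end{equation}
where $C$ depends only on $H$ and on a bound for $V$ along $\gamma$.
\end{lem}

\begin{proof}
Set $w=\dot\gamma-V$. By \eqref{HJ}, $e$ is the integral of
\begin{equation*}
E=L(t,\gamma,V+w)-L(t,\gamma,V)-\partial_vL(t,\gamma,V)\,w.
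\end{equation*}
Convexity gives $E\ge\kappa\min(\Vert w\Vert,\Vert w\Vert^2)$, where $\kappa>0$ depends only on $H$ and on the bound for $V$. Thus $\Vert w\Vert\le\sqrt{E/\kappa}+E/\kappa$, and the Cauchy--Schwarz inequality concludes.
\end{proof}

\subsection{Sliding}

Let $\xi=(x,\gamma)$ be a trial curve and let $a$ be a starting time with $m(a,x)>3$. Since $\Pi$ is a local diffeomorphism on $\{m>0\}$, we can lift $\gamma$. We obtain a curve $y(t)\in\tL$, defined on a maximal interval of $[a,b]$ beginning at $a$, such that
\begin{equation}
y(a)=x,\qquad q_{y(t)}(t)=\gamma(t),\qquad m_\xi(t):=m(t,y(t))>0.
\end{equation}
The set $\{m\ge1\}$ is a compact set of regular points of $\sL$. Hence the lift can be continued as long as $m_\xi\ge1$ and $t\le b$. Along a path of trial curves, the existence of the lift on a given compact interval is an open condition, and the lift varies continuously.

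For $\theta$ in the domain of the lift, the \emph{slide} of $\xi$ up to time $\theta$ is the trial curve $\xi^\theta$ made of the point $y(\theta)$ and of the curve equal to $q_{y(\theta)}$ before time $\theta$ and to $\gamma$ afterwards. It has $\theta$ as a starting time, and $\xi^a=\xi$. Its action is
\begin{equation*}
S(\xi^\theta)=h(\theta,y(\theta))+\int_\theta^bL(t,\gamma,\dot\gamma)\,dt.
\end{equation*}
Locally, the decrease of this quantity is the defect of calibration of $\gamma$ for the solution $u$ such that $h=u\circ\Pi$. So $S(\xi^\theta)$ is non-increasing in $\theta$, and sliding is a descent.

Along an orbit, the countdown decreases. The next lemma says that making it increase has a definite cost.

\begin{lem}\label{Climb}
There is $c_0>0$ with the following property. If the lift of $\xi$ is defined at times $t'<t''$, with $m_\xi(t')\le2$ and $m_\xi(t'')\ge3$, then $S(\xi^{t''})\le S(\xi)-c_0$.
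\end{lem}

\begin{proof}
Increasing $t'$, we may assume that $m_\xi(t')=2$ and that $m_\xi\ge2$ on $[t',t'']$. Let $t^*=\min(t'',t'+\frac12)$ and $e=S(\xi^{t'})-S(\xi^{t^*})$. Let $z(t)\in\cL_t$ be the point above $\gamma(t)$ given by the lift. The local solutions $u$ have bounded second derivatives on $\{m\ge2\}$. Hence $\dot z$ differs from the Hamiltonian vector field by at most a constant times $\Vert\dot\gamma-V\Vert$. By \eqref{DefectEst} and Gronwall's inequality, $z(t^*)$ is within $C(\sqrt e+e)$ of $\phi_H^{t',t^*}(z(t'))$.

The function $m$ is continuous on the compact manifold $\sL$. So there is a uniform $c_0>0$ such that $e<c_0$ implies
\begin{equation*}
\big|m_\xi(t^*)-\big(2-(t^*-t')\big)\big|\le\tfrac14.
\end{equation*}
If $t^*=t''$, this contradicts $m_\xi(t'')\ge3$. Otherwise it gives $m_\xi(t^*)<2$, which is also impossible. Thus $e\ge c_0$.
\end{proof}

It follows that the orbits in $\{m=+\infty\}$ are local minimizers in a uniform sense.

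\begin{lem}\label{Basin}
Let $y\in\tL$ be such that $m(\cdot,y)=+\infty$. If a path starts at $\xi_{b,y}$ and satisfies $S<h(b,y)+c_0$, then it satisfies $S\ge h(b,y)$.
\end{lem}

\begin{proof}
Write the path as $\xi_s=(x_s,\gamma_s)$, $s\in[0,1]$. Choose a common starting time $a$ with $m(a,x_s)>3$ for all $s$. Let $I$ be the set of $s$ for which the lift of $\xi_s$ exists on $[a,b]$ and ends at $y$. It contains $0$. It is open, because $y$ is isolated among the points $y'$ with $q_{y'}(b)=q_y(b)$.

For $s\in I$ we have $\xi_s^b=\xi_{b,y}$, so that $0\le S(\xi_s)-S(\xi_s^b)<c_0$. Since $m_{\xi_s}(b)=+\infty$, Lemma \ref{Climb} shows that $m_{\xi_s}>2$ on $[a,b]$. If $s\in\overline I$, continuity gives $m_{\xi_s}\ge2$ wherever the lift is defined. The lift therefore exists on $[a,b]$, and it ends at $y$. Hence $I=[0,1]$, and $S(\xi_s)\ge S(\xi_s^b)=h(b,y)$ for all $s$.
\end{proof}

\subsection{Shortening}

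Sliding stops before the caustic. To go through it, we use broken extremals.

For small $t''-t'$, the derivative of $q(t'')$ with respect to $p(t')$ along an orbit of $\sL$ is close to $(t''-t')\partial_{pp}H$, and so it is invertible. The implicit function theorem gives a step $\rho=1/n$, with $n\ge2$ an integer, and constants $\varepsilon_*>0$ and $K\ge1$ with the following properties. Let $y\in\tL$ and $\rho\le t''-t'\le2\rho$. Let $q'$ and $q''$ be within $\varepsilon\le\varepsilon_*$ of $q_y(t')$ and $q_y(t'')$. Then $(t',q')$ and $(t'',q'')$ are joined by an extremal that is $K\varepsilon$-close to $q_y$ in the $C^1$ topology, and this is the only one in a fixed $C^1$ neighbourhood of $q_y$. We call it a \emph{short extremal}.

Its action $A(t',q';t'',q'')$ is $C^1$, and $C^2$ in $(q',q'')$. We have $\partial_{q'}A=-p(t')$ and $\partial_{q''}A=p(t'')$, and $\partial^2_{q'q''}A$ is invertible. As a function of $(t'',q'')$, the action solves \eqref{HJ}. The associated vector field $V$ is uniformly bounded and Lipschitz, and its integral curves are the short extremals issued from $(t',q')$.

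Let $\xi=(y,\gamma)$ be a trial curve with starting time $\theta$. Set $t_i=\theta+i\rho$ for $i\ge-1$, and $q_{-1}=q_y(t_{-1})$. We define the \emph{shortening} $\xi^{[r]}$ for $r\in[t_i,t_{i+1}]$ by induction on $i\ge0$. Its point in $\tL$ is $y$. Its curve is $q_y$ until time $t_{-1}$, then the succession of short extremals joining
\begin{equation*}
(t_{-1},q_{-1}),\ \dots,\ (t_{i-1},q_{i-1}),\ (r,\gamma(r)),
\end{equation*}
and then $\gamma$ after time $r$. The next vertex $q_i$ is the position at time $t_i$ of the curve obtained for $r=t_{i+1}$. By the uniqueness of short extremals, the two definitions of $\xi^{[t_{i+1}]}$ agree, and $\xi^{[\theta]}=\xi$.

\begin{lem}\label{Short}
For each integer $T\ge1$, there are $\varepsilon_T>0$ and $K_T\ge1$ with the following properties. Let $\xi=(y,\gamma)$ have starting time $\theta$ and final time $b$. Let $\theta\le r\le\min(b,\theta+T)$, and assume that
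\begin{equation*}
\Delta:=\max_{[\theta,r]}\dist(\gamma,q_y)\le\varepsilon_T.
\end{equation*}
\begin{enumerate}[label=\roman*.]
\item The shortening $\xi^{[r]}$ is defined. It depends continuously on $(\xi,\theta,r)$, in the sense of paths. Its curve is within $K_T\Delta$ of $q_y$ on $(-\infty,r]$.
\item The family $\xi^{[r']}$, $\theta\le r'\le r$, is a descent that leaves the curve unchanged on $[r,b]$.
\item The gain $e=S(\xi)-S(\xi^{[r]})$ satisfies $\Delta\le K_T(\sqrt e+e)$.
\end{enumerate}
\end{lem}

\begin{proof}
The construction has at most $nT+1$ steps, and each step multiplies the distance to $q_y$ by at most $K$. This proves i for $\varepsilon_T$ small.

For $r'\in[t_i,t_{i+1}]$, set $u_i=A(t_{i-1},q_{i-1};\cdot,\cdot)$. Then
\begin{equation*}
S(\xi^{[r']})=\text{constant}+u_i(r',\gamma(r'))+\int_{r'}^bL(t,\gamma,\dot\gamma)\,dt.
\end{equation*}
By Lemma \ref{Defect} this is non-increasing in $r'$, which proves ii. Moreover, $e$ is the sum of the defects of $\gamma$ for the functions $u_i$ on the intervals $I_i=[t_i,t_{i+1}]\cap[\theta,r]$.

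Let $c_i$ be the short extremal from $(t_{i-1},q_{i-1})$ to $(t_i,\gamma(t_i))$, prolonged until time $t_{i+1}$. If $\varepsilon_T$ is small, it stays in the domain of $u_i$ on $I_i$. There it is the integral curve through $\gamma(t_i)$ of the vector field of $u_i$. By \eqref{DefectEst} and Gronwall's inequality,
\begin{equation}\label{ShortEst}
\dist(\gamma,c_i)\le C(\sqrt e+e)\quad\text{on }I_i.
\end{equation}
We claim that $c_i$ is within $C_i(\sqrt e+e)$ of $q_y$ in the $C^1$ topology, with uniform constants $C_i$. This holds for $c_0=q_y$. If it holds for $c_i$ and $t_{i+1}\le r$, then by \eqref{ShortEst} the points $q_{i-1}=c_i(t_{i-1})$ and $\gamma(t_{i+1})$ are within $(C_i+C)(\sqrt e+e)$ of $q_y(t_{i-1})$ and $q_y(t_{i+1})$. The short extremal that joins them agrees with $c_{i+1}$ on $[t_i,t_{i+1}]$, so the claim holds for $c_{i+1}$. The claim and \eqref{ShortEst} give iii.
\end{proof}

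For $\varepsilon>0$, let $g_T(\varepsilon)>0$ be the solution $e$ of $K_T(\sqrt e+e)=\varepsilon$. By iii, the shortening gains at least $g_T(\varepsilon)$ whenever $\Delta\ge\varepsilon$.

\section{Lowering the Action beyond the Caustic}\label{SecLower}

We first treat a trial curve that starts on an orbit about to reach the caustic.

\begin{lem}\label{Cross}
There is $\delta_1>0$ with the following property. Let $\xi=(y,\gamma)$ have a starting time $\theta$ with $m(\theta,y)=1$, and final time $b\ge\theta+2$. Then $\xi$ can be lowered by $\delta_1$ before time $\theta+2$.
\end{lem}

\begin{proof}
\textit{A finite-dimensional function.} Set $t_i=\theta+i\rho$, so that $t_n=\theta+1$ is a singular time for $y$ and $t_{2n}=\theta+2$. For $q_{-1}$ near $q_y(t_{-1})$, let $y'$ be the point near $y$ with $q_{y'}(t_{-1})=q_{-1}$, and set $u(q_{-1})=h(t_{-1},y')$. For points $q_i$ near $q_y(t_i)$, consider the $C^2$ function
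\begin{equation*}
F(q_{-1},\dots,q_{2n-1};q_{2n})=u(q_{-1})+\sum_{i=0}^{2n}A(t_{i-1},q_{i-1};t_i,q_i).
\end{equation*}
Take $q_{2n}=\gamma(\theta+2)$, when this point is close enough to $q_y(t_{2n})$. Up to a constant, $F$ is then the action of the trial curve that follows $q_{y'}$, then the short extremals between the vertices, and then $\gamma$.

For every $x$ near $y$, the points $q_i=q_x(t_i)$ satisfy the equations
\begin{equation}\label{Crit}
\partial_{q_i}F=0,\qquad -1\le i\le2n-1.
\end{equation}
Let $Q$ be the Hessian of $F$ in the variables $q_{-1},\dots,q_{2n-1}$, at the point that corresponds to $x=y$. It is block tridiagonal.

\textit{The form $Q$ takes a negative value.} For $v\in T_y\tL$, let $J(t)$ be the derivative of $x\mapsto q_x(t)$ in the direction $v$. Since $t_n$ is singular, we can choose $v\ne0$ with $J(t_n)=0$. Since $m(t_{n-1},y)>0$, we have $J(t_{n-1})\neq0$. Define $W$ by $W_i=J(t_i)$ for $i\le n$ and $W_i=0$ for $i\ge n$. Differentiating \eqref{Crit} gives $(QW)_i=0$ for $i<n$, and hence $Q(W,W)=0$. On the other hand, $(QW)_n$ is the image of $J(t_{n-1})$ under the invertible map $\partial^2_{q'q''}A$, so $QW\ne0$. Therefore $Q$ is not positive semi-definite.

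The second derivatives of $F$ depend continuously on the vertices and on the point of the compact set $\{m=1\}\subset\sL$. Covering this set by finitely many neighbourhoods, we find uniform constants $r_0,\kappa>0$ with the following property. Through every configuration $(q_i)$ that is $r_0$-close to $(q_y(t_i))$, there passes a coordinate segment, parametrized by $[-r_0,r_0]$ and keeping $q_{2n}$ fixed, along which $F''\le-\kappa$. On one of its two halves $F$ is non-increasing, and it drops by at least $\kappa r_0^2/2$.

\textit{Conclusion.} Let $\varepsilon=\min(\varepsilon_2,r_0/K_2)$. If $\dist(\gamma,q_y)$ reaches $\varepsilon$ on $[\theta,\theta+2]$, we shorten up to the first time when it does, and gain $g_2(\varepsilon)$. Otherwise we shorten up to time $\theta+2$. This yields a broken extremal whose vertices are $r_0$-close to the $q_y(t_i)$, and we lower it by $\kappa r_0^2/2$ along the segment. We take $\delta_1=\min(g_2(\varepsilon),\kappa r_0^2/2)$.
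\end{proof}

The next proposition is the place where it matters that $\cL$ is embedded.

\begin{prop}\label{Toll}
There are $\varepsilon_0,\delta_0>0$ with the following property. Let $\xi=(x,\gamma)$ be a trial curve with final time $b$, let $N\ge1$ be an integer, and let $t\le b-2N$. Assume that there is $z\in\tL$ with
\begin{equation*}
m(t,z)\le0\qquad\text{and}\qquad\dist(\gamma,q_z)\le\varepsilon_0\ \text{ on }[t,t+2N].
\end{equation*}
Then $\xi$ can be lowered by $N\delta_0$ before time $t+2N$.
\end{prop}

\begin{proof}
The sets $\{m\ge1\}$ and $\{m\le0\}$ are disjoint compact subsets of $\T^1\times T^*M$. Distinct orbits have distinct projections on every time interval. Hence there is $\varepsilon_0\in(0,\varepsilon_2]$ such that
\begin{equation}\label{Sep}
m(t,y)\ge1\ \text{ and }\ m(t,z)\le0\quad\Longrightarrow\quad\max_{[t,t+2]}\dist(q_y,q_z)\ge2\varepsilon_0.
\end{equation}
Set $\delta_0=\min(\delta_1,g_2(\varepsilon_0))$.

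Assume first that $N=1$. Choose a starting time $a\le t$ with $m(a,x)>3$. If $m_\xi$ reaches $1$ on $[a,t]$, we slide up to the first time $\theta$ when it does. Lemma \ref{Cross} then lowers $\xi^\theta$ by $\delta_1$ before time $\theta+2\le t+2$.

Otherwise we slide up to time $t$. We get a trial curve with starting time $t$, whose point $y\in\tL$ satisfies $m(t,y)>1$. By \eqref{Sep}, the function $\dist(\gamma,q_y)$, which vanishes at time $t$, reaches $\varepsilon_0$ on $[t,t+2]$. Shortening up to the first time when it does, we gain $g_2(\varepsilon_0)$.

For general $N$, apply this case successively on the intervals $[t+2j,t+2j+2]$ for $j=0,\dots,N-1$. We have $m(t+2j,z)\le0$, and each step leaves the curve unchanged on the later intervals.
\end{proof}

\section{The Birkhoff Theorem for the Lagrangian Submanifold $\sL$}\label{SecProof}

\subsection{Setting and Notations}

Fix $x\in\tL$ with $m(\cdot,x)=+\infty$.

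\begin{defi}
For $b\in\R$, the \emph{height} $D(b)$ is the infimum of the numbers $c$ for which there is a path that starts at $\xi_{b,x}$, satisfies $S<h(b,x)+c$ throughout, and ends with $S<h(b,x)-1$. We set $D(b)=+\infty$ if there is no such path.
\end{defi}

Lemma \ref{Basin} gives
\begin{equation}\label{Lower}
D(b)\ge c_0\qquad\text{for all }b\in\R.
\end{equation}
We will show that $D(0)$ is finite, and then that $D$ decreases at a definite rate.

\subsection{Finiteness of the Height}

\begin{prop}\label{Finite}
We have $D(0)<+\infty$.
\end{prop}

\begin{proof}
The manifold $\tL$ is connected and $m(0,\cdot)$ takes the value $-\infty$. So there is a $C^1$ arc $(x_s)_{s\in[0,1]}$ in $\tL$ with $x_0=x$ and $m(0,x_1)=-\infty$. Stopping it at the first point where $m(0,\cdot)=-\infty$, we may assume that $m(0,x_s)>-\infty$ for $s<1$. Define
\begin{equation*}
\gamma_s(t)=
\begin{cases}
q_{x_s}(t)&\text{if }t\le-1,\\
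q_{x_{-ts}}(t)&\text{if }-1\le t\le0.
\end{cases}
\end{equation*}
All these curves end at $q_x(0)$. For each $s_0<1$, the family $\xi_s=(x_s,\gamma_s)$, $0\le s\le s_0$, is a path that starts at $\xi_{0,x}$. Its action satisfies
\begin{equation*}
S(\xi_s)=h(-1,x_s)+\int_{-1}^0L(t,\gamma_s,\dot\gamma_s)\,dt<h(0,x)+C,
\end{equation*}
with $C$ independent of $s_0$, because the middle expression is continuous on $[0,1]$.

Choose $N$ with $N\delta_0>C+1$, and then $s_0$ so close to $1$ that $m(-1-2N,x_{s_0})\le0$. Apply Proposition \ref{Toll} with $z=x_{s_0}$ and $t=-1-2N$. It prolongs the path by a descent that ends with $S<h(0,x)-1$. Hence $D(0)\le C$.
\end{proof}

\subsection{Decay of the Height}\label{SecDecay}

We use Hahn's insertion theorem: if $f_-\le f_+$ are real functions on an interval, with $f_-$ upper semicontinuous and $f_+$ lower semicontinuous, then some continuous function lies between them.

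\begin{prop}\label{Decay}
For every $R>0$, there are an integer $T\ge1$ and a number $\delta>0$ such that
\begin{equation*}
D(b)\le R\quad\Longrightarrow\quad D(b+T)\le D(b)-\delta.
\end{equation*}
\end{prop}

\begin{proof}
\textit{1. Choice of the constants.} Choose $N$ with $N\delta_0>R+2$, and set $T=2N+3$. Choose $\varepsilon\in(0,\varepsilon_T]$ with $K_T\varepsilon\le\varepsilon_0$, and so small that for all $b\in\R$ and $y\in\tL$,
\begin{equation}\label{Inj}
q_y(b)=q_x(b)\ \text{ and }\ \max_{[b,b+1]}\dist(q_y,q_x)\le\varepsilon\quad\Longrightarrow\quad y(b)=x(b)\ \text{ in }T^*M.
\end{equation}
This is possible by compactness. Indeed, closeness of the projections on $[b,b+1]$ forces $y(b)$ to be close to $x(b)$. Moreover, the projection $\sL\to\T^1\times M$ is locally injective at each point of the compact set $\{m=+\infty\}$. We set
\begin{equation*}
\delta=\min\big(c_0,\,g_T(\varepsilon/2)\big).
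\end{equation*}

Assume that $D(b)\le R$, and let $0<\eta\le1$. Take a path as in the definition of $D(b)$, along which $S<h(b,x)+D(b)+\eta$. Prolong all its curves by $q_x$ on $[b,b+T]$. With the notations
\begin{equation*}
\bar h=h(b+T,x),\qquad c=\bar h+D(b)+\eta,
\end{equation*}
we get a path $\xi_s=(x_s,\gamma_s)$, $s\in[0,1]$, such that
\begin{equation*}
\xi_0=\xi_{b+T,x},\qquad S(\xi_s)<c,\qquad S(\xi_1)<\bar h-1.
\end{equation*}
It suffices to construct a path from $\xi_0$ that satisfies $S\le c-\delta$ and ends with $S<\bar h-1$. The proposition then follows by letting $\eta\to0$.\\

\textit{2. Sliding.} Let $a<b$ be a common starting time with $m(a,x_s)>3$ for all $s$. Define
\begin{equation*}
\theta_-(s)=\inf\{t\in[a,b]\;|\;m_{\xi_s}(t)<2\},\qquad
\theta_+(s)=\inf\{t\in[a,b]\;|\;m_{\xi_s}(t)\le1\},
\end{equation*}
where the infimum of the empty set is $b$. The lift of $\xi_s$ exists on $[a,\theta_+(s)]$. By the continuity of lifts, $\theta_-$ is upper semicontinuous and $\theta_+$ is lower semicontinuous. Choose a continuous function $\theta$ with $\theta_-\le\theta\le\theta_+$.

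The slides $\xi'_s=\xi_s^{\theta(s)}$ form a path. We denote by $y_s\in\tL$ the point of $\xi'_s$. The curve of $\xi'_s$ is still $\gamma_s$ after the starting time $\theta(s)$.\\

\textit{3. Shortening.} On the interval $I_s=[\theta(s),\theta(s)+T]$, set $d_s(t)=\dist(\gamma_s(t),q_{y_s}(t))$ and $\Delta(s)=\max_{I_s}d_s$. Define
\begin{equation*}
r_-(s)=\inf\{t\in I_s\;|\;d_s(t)>\varepsilon/2\},\qquad
r_+(s)=\inf\{t\in I_s\;|\;d_s(t)\ge\varepsilon\},
\end{equation*}
where the infimum of the empty set is $\theta(s)+T$. As before, choose a continuous function $r$ with $r_-\le r\le r_+$. We have $d_s\le\varepsilon\le\varepsilon_T$ on $[\theta(s),r(s)]$. By Lemma \ref{Short}, the shortenings $\xi''_s=(\xi'_s)^{[r(s)]}$ form a path, and
\begin{equation*}
S(\xi''_s)\le S(\xi'_s)\le S(\xi_s)<c.
\end{equation*}
Neither operation changes the orbit $\xi_0$, so $\xi''_0=\xi_0$.\\

\textit{4. The new path is lower outside a closed set.} Consider the closed set
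\begin{equation*}
Z=\{s\in[0,1]\;|\;\Delta(s)\le\varepsilon/2\ \text{ and }\ m(\theta(s),y_s)\le3\}.
\end{equation*}
It does not contain $0$. We claim that
\begin{equation}\label{Claim}
S(\xi''_s)\le c-\delta\qquad\text{for }s\notin Z.
\end{equation}
There are three cases.

\begin{enumerate}[label=(\alph*)]
\item If $\Delta(s)>\varepsilon/2$, then $d_s(r_-(s))=\varepsilon/2$. Since $r(s)\ge r_-(s)$, the shortening gains at least $g_T(\varepsilon/2)$.

\item If $\Delta(s)\le\varepsilon/2$ and $\theta(s)<b$, then $m_{\xi_s}(\theta(s))>3$ because $s\notin Z$. Also $\theta_-(s)<b$, so that $m_{\xi_s}(\theta_-(s))=2$. By Lemma \ref{Climb}, the slide gains at least $c_0$.

\item If $\Delta(s)\le\varepsilon/2$ and $\theta(s)=b$, then $\gamma_s=q_x$ on $I_s$. By \eqref{Inj}, $y_s$ and $x$ define the same orbit in $T^*M$. Thus $m(\cdot,y_s)=+\infty$, and $\xi'_s=\xi_{b+T,y_s}$. This trial curve is joined to $\xi_0$ by a path along which $S<c$. Suppose that $S(\xi'_s)>c-c_0$. Lemma \ref{Basin}, applied to $y_s$, then gives
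\begin{equation*}
\bar h=S(\xi_0)\ge S(\xi'_s)>c-c_0=\bar h+D(b)+\eta-c_0,
\end{equation*}
which contradicts \eqref{Lower}. So $S(\xi'_s)\le c-c_0$.
\end{enumerate}
This proves \eqref{Claim}.\\

\textit{5. Conclusion.} If $Z$ is empty, the path $(\xi''_s)_{s\in[0,1]}$ has the required properties.

Otherwise, let $s_1=\min Z>0$. By \eqref{Claim} and continuity, $S(\xi''_s)\le c-\delta$ on $[0,s_1]$. Write $\theta_1=\theta(s_1)$ and $z=y_{s_1}$. Since $\Delta(s_1)\le\varepsilon/2$, we have $r(s_1)=\theta_1+T$. By Lemma \ref{Short}, the curve of $\xi''_{s_1}$ is within $K_T\varepsilon\le\varepsilon_0$ of $q_z$ on the interval
\begin{equation*}
[\theta_1+3,\theta_1+T]=[\theta_1+3,\theta_1+3+2N].
\end{equation*}
Moreover $m(\theta_1+3,z)\le0$. Proposition \ref{Toll} gives a descent from $\xi''_{s_1}$ whose final action is less than
\begin{equation*}
c-N\delta_0<(\bar h+R+1)-(R+2)=\bar h-1.
\end{equation*}
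The path $(\xi''_s)_{s\in[0,s_1]}$, followed by this descent, has the required properties.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Core}]
By Proposition \ref{Finite}, we can apply Proposition \ref{Decay} with $R=D(0)$. By induction, $D(kT)\le D(0)-k\delta$ for every integer $k\ge0$. This contradicts \eqref{Lower}.
\end{proof}

\subsection{Proofs of the Main Results}

\begin{proof}[Proof of Theorem \ref{Main} and Corollary \ref{CorAut}]
If the Maslov class of $\sL$ vanishes, Proposition \ref{Count} and Theorem \ref{Core} show that $\sL$ has no singular point. Conversely, assume that there is no singular point. The planes $T_z\cL_t$ are then graphs of symmetric maps from the horizontal to the vertical space. They can be deformed linearly to the horizontal planes, whose phase is constant. So the Maslov class of $\sL$ vanishes. The corollary is the case $\sL=\T^1\times\cL$.
\end{proof}

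\begin{proof}[Proof of Corollary \ref{CorGraph}]
By Theorem \ref{Main}, the maps $\cL_t\to M$ are coverings, and their number of sheets does not depend on $t$. Suppose that it is at least two. This excludes case iii. The set
\begin{equation*}
Y=\{(z,z')\in\cL\times\cL\;|\;\pi(z)=\pi(z'),\ z\neq z'\}
\end{equation*}
is a finite cover of $M$. The difference of the two pull-backs of $\lambda$ is a closed one-form on $Y$, and it has no zero because $z\ne z'$. In particular it is not exact, which excludes case iv. By Tischler's theorem \cite{Tis70}, a closed manifold that carries a closed one-form without zeros fibres over the circle. This excludes case ii.

If $M$ is a torus, then $\cL$ is a torus and the covering has a deck transformation $\sigma\neq\mathrm{id}$, which is a translation. The form $\lambda-\sigma^*\lambda$ on $\cL$ is exact and has no zero. This excludes case i.
\end{proof}

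\begin{proof}[Proof of Corollary \ref{CorEucl}]
Let $\cL$ be contained in a level of $H$ and in $\{|q|<r,\ |p|<r\}$. Let $\beta:\R^d\to[0,1]$ be smooth, compactly supported, and equal to $1$ on the ball of radius $2r$. Let $G:\R^d\to\R$ be a smooth superlinear convex function that vanishes for $|p|\le r$ and has positive definite Hessian for $|p|>r$. For a large constant $C$, the function
\begin{equation*}
H'(q,p)=\beta(q)\big(\beta(p)H(q,p)+C\,G(p)\big)+(1-\beta(q))\,|p|^2
\end{equation*}
defines an autonomous Tonelli Hamiltonian on the cotangent bundle of a large flat torus. It agrees with $H$ near $\cL$, so $\cL$ is invariant. Since $\cL$ does not project onto the torus, it is not a multigraph. By Corollary \ref{CorAut}, its Maslov class is non-zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Rec}]
\textit{1. Convergence of the arguments.} In a Weinstein neighbourhood of $\cL_\omega$, with projection $\mathrm{pr}$, write $\cL_{n_k}$ as the graph of $df_k$. Through $\phi_H^{n_k}$ and $\mathrm{pr}$, the function $\vartheta(n_k,\cdot)$ becomes a function $\vartheta_k$ on $\cL_\omega$. The maps $e^{2\pi i\vartheta_k}$ converge uniformly to the phase of $\cL_\omega$. By Proposition \ref{Index}, $\vartheta$ is bounded along the orbit that has finitely many singular times. So each $\vartheta_k$ takes a value in a fixed bounded set. After an extraction, $\vartheta_k$ converges uniformly to a continuous argument $\vartheta_\omega$ of the phase of $\cL_\omega$.\\

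\textit{2. Closing.} Let $k<l$ be large. Let $F$ be the product of $(f_l-f_k)\circ\mathrm{pr}$ with a fixed cut-off function equal to $1$ near $\cL_\omega$. The flow $\phi_F^s$, $s\in[0,1]$, carries $\cL_{n_l}$ to $\cL_{n_k}$ through the graphs of $df_l+s(df_k-df_l)$. Let $\chi:\R\to[0,1]$ be a fixed smooth function that vanishes for $t\le-\frac23$ and equals $1$ for $t\ge-\frac13$. For $t\in[n_k,n_l]$, set
\begin{equation*}
H'(t,\cdot)=H(t,\cdot)+\chi'(t-n_l)\,F\circ\phi_H^{t,n_l},
\end{equation*}
and extend $H'$ with period $n_l-n_k$. On $[n_k,n_l]$, its flow is
\begin{equation*}
\phi_{H'}^{n_k,t}=\phi_H^{n_l,t}\circ\phi_F^{\chi(t-n_l)}\circ\phi_H^{n_k,n_l}.
\end{equation*}
The perturbation is supported in a fixed compact subset of $T^*M$, and it is $C^2$-small in the space variables. Hence $H'$ is Tonelli, and its period map preserves $\cL_{n_k}$.

The isotopy of $H'$ is homotopic, with fixed ends, to that of $H$ followed by that of $F$. Along the latter the submanifolds stay $C^1$-close to $\cL_\omega$, so the argument of their phase stays close to $\vartheta_\omega$. After one period, the argument on $\cL_{n_k}$ has thus changed by a small integer, which must be zero. The suspension of $\cL_{n_k}$ for $H'$ therefore has zero Maslov class.

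After rescaling time, Theorem \ref{Main} shows that $\cL_t$ is a multigraph for $n_k\le t\le n_l-1$. Letting $l\to\infty$, we see that $\cL_t$ is a multigraph for all large $t$. The same argument with $\cL_\alpha$ treats all large negative $t$.\\

\textit{3. Intermediate times.} Let $t_0<t_1$ be such that $\cL_t$ is a multigraph for $t\le t_0$ and for $t\ge t_1$. The functions $\mu(t_0,\cdot)$ and $\mu(t_1,\cdot)$ are constant. By \eqref{Mono}, all orbits have the same number of singular times in $(t_0,t_1)$, counted with multiplicity. It remains to find one orbit that has none.

The closed manifold $\cL_{t_0}$ covers $M$. The function $L(t,\pi(z),d\pi\,w)-\lambda(w)$ is a Tonelli Lagrangian on its tangent bundle. Minimize the corresponding action on $[t_0,t_1]$ among curves in $\cL_{t_0}$ with a given final point and a free initial point. By Tonelli's theorem \cite{Mat91}, a minimizer exists and projects to an extremal $\gamma$. The free end condition says that the initial momentum of $\gamma$ is the initial point of the minimizer, which lies in $\cL_{t_0}$.

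Write $\cL_{t_0}$ near this point as the graph of $du$. Since $\lambda$ is closed on $\cL_{t_0}$, the curve $\gamma$ minimizes $u(\gamma(t_0))+\int_{t_0}^{t_1}L\,dt$ among nearby curves with the same final point. By Jacobi's necessary condition \cite{Dui76}, its orbit has no singular time in $(t_0,t_1)$.
\end{proof}

\end{document}
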